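\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\mC}{\mathcal C}
\newcommand{\mG}{\mathcal G}
\newcommand{\mK}{\mathcal K}
\newcommand{\mM}{\mathcal M}
\newcommand{\mO}{\mathcal O}
\newcommand{\mS}{\mathcal S}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Large-amplitude steady interfacial waves]{Large-amplitude steady interfacial waves with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study periodic traveling waves on the interface between two deep irrotational fluids, in the presence of surface tension, gravity and shear. For arbitrary densities and all sufficiently short wavelengths (all wavelengths, if gravity and shear are absent) we determine how the global bifurcation continuum ends. If the fluids differ in density or in current, it ends at smooth waves whose interface touches itself. Otherwise the amplitude tends to infinity and the wave speed to an explicit limit. In particular, the two-fluid Euler equations have stationary splash singularities at every density ratio.
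\end{abstract}

\maketitle

\section{Introduction}

Short waves on the interface between two immiscible fluids are governed by a competition between surface tension, which flattens the interface, and the suction that each fluid exerts as it flows past a protrusion of the other. Steep waves of this kind need not be graphs. They can overturn, and their amplitude may then be limited by the collision of neighboring flanks.

When the upper fluid is absent and gravity is neglected, this behavior can be read off from Crapper's explicit solutions \cite{Cr}, the highest of which touches itself and encloses a bubble. These solutions persist under small gravity \cite{AAW, CEG1}. For two fluids no such formulas are known. Ambrose, Strauss and Wright \cite{ASW} constructed global continua of interfacial waves for arbitrary densities, gravity and shear. Their theorem ends with a list of alternatives: a continuum may return to the flat state, its waves may become arbitrarily fast or long, their curvature or vortex sheet strength may become singular, or the interface may approach self-intersection. Similar lists occur in other global theories with surface tension \cite{WW, HTW}. The question of which alternative occurs for two fluids has been explored numerically in \cite{AAPW}.

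Self-contact of a two-fluid interface has received particular attention, since it cannot develop in finite time while the solution remains locally smooth \cite{FIL, CS}. C\'ordoba, Enciso and Grubic found steady interfaces arbitrarily close to self-contact \cite{CEG1}, and later steady interfaces that do touch themselves \cite{CEG2}. Both constructions perturb Crapper's waves, and so require the upper fluid to be very light. To our knowledge, neither the existence of such \emph{splash waves} nor the fate of the continua has been established for fluids of comparable densities.

Our aim is to answer these questions by means of \emph{a priori} bounds. We follow the strategy of Constantin, Strauss and V\u{a}rv\u{a}ruc\u{a} \cite{CSV} for gravity waves with favorable vorticity. They propagate sign conditions along the bifurcation curve, use these to discard the terms that cannot be estimated, and then exploit the positive kernel of the Dirichlet--Neumann operator at the crest and the trough. For us the term to be discarded is the entire contribution of the second fluid. It has the right sign because the two fluid speeds turn out to vary monotonically along the interface, in opposite directions.

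Let $\rho_1,\rho_2$ be the densities of the lower and upper fluids, $U_1,U_2$ their horizontal velocities at infinity, $T$ the surface tension and $g$ the gravitational acceleration. We write $c$ for the wave speed and $\mathbf u_1,\mathbf u_2$ for the velocity fields relative to the wave. Two continua $\mK_\pm$ of symmetric waves of wavelength $2\pi/k$, without self-intersections, bifurcate from the flat state. A sequence in such a continuum \emph{escapes} if it has no limit point there. Precise definitions are given in Section 2.

\begin{theorem}\label{main}
Let $\rho_1,\rho_2,T>0$ and $g,U_1,U_2\in\R$. There is $k_0\ge0$, with $k_0=0$ if $g(\rho_1-\rho_2)=0$ and $U_1=U_2$, such that the following hold for every $k>k_0$ and for $\mK=\mK_\pm$. Here $C$ is an absolute constant.

(i) $\mK$ contains escaping sequences and does not return to the flat state. Its nontrivial waves have one crest and one trough per wavelength. Their curvature is bounded by $Ck$, and $\rho_j|\mathbf u_j|^2\le CTk$ throughout each fluid.

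(ii) If $(\rho_1,U_1)\ne(\rho_2,U_2)$, every escaping sequence has a subsequence that converges, with all derivatives, to a splash wave. In particular, $\mK$ contains overhanging waves.

(iii) If $\rho_1\neq\rho_2$, the bubbles of these splash waves consist of the lighter fluid. With $\ep=|\rho_1-\rho_2|/\max\{\rho_1,\rho_2\}$, all waves in $\mK$ have amplitude at most $C/(k\sqrt\ep)$, and the splash waves have amplitude at least $1/(Ck\sqrt\ep)$.

(iv) If $(\rho_1,U_1)=(\rho_2,U_2)$, then along every escaping sequence the amplitude tends to infinity and
\[\rho_1(c-U_1)^2\to\frac{2Tk}{\pi}.\]
\end{theorem}

\begin{corollary}\label{iff}
For any $\rho_1,\rho_2,T,L>0$ and $g,U_1,U_2\in\R$, splash waves with (not necessarily minimal) period $L$ exist if and only if $(\rho_1,U_1)\ne(\rho_2,U_2)$.
\end{corollary}

Section 2 contains the governing equations and the bifurcation theory. In Section 3 we show how monotonicity propagates. The \emph{a priori} bounds are derived in Section 4, and in Section 5 they are used to prove the main results. Section 6 explains the results in physical terms, and the Appendix supplies standard background.

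Some restriction on the wavelength is necessary, since under strong shear the continuum can be a closed loop (see the remark in Section 5). We do not determine the best value of $k_0$, and the fate of the continua of long waves under gravity remains open.

\section{Preliminaries}

We move with the wave and measure lengths in units of $1/k$. The interface $\mS$ is a simple $2\pi$-periodic curve in the $(X,Y)$-plane, symmetric about $X=0$, which separates the lower fluid $\Omega_1$ from the upper fluid $\Omega_2$. We parametrize it from left to right by arc length $s$, with $X(0)=0$, and denote by $2\ell$ the length of one period, so that $X(\ell)=\pi$. The tangent angle $\theta$ is odd and $2\ell$-periodic, and $\kappa=\theta_s$ is the curvature. We fix the mean level by $\int_0^\ell Y\,dX=0$ and write $H=\max_\mS Y-\min_\mS Y$ for the amplitude.

Let $\psi_j$ be the periodic function determined by
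\begin{equation}\label{psi}
\Delta\psi_j=0\ \text{ in }\Omega_j,\qquad \psi_j=0\ \text{ on }\mS,\qquad \psi_j-Y\ \text{ bounded}.
\end{equation}
Then $\mathbf u_j=(U_j-c)(\partial_Y\psi_j,-\partial_X\psi_j)$. On $\mS$ we put
\[p=|\nabla\psi_1|,\qquad q=|\nabla\psi_2|.\]
The holomorphic functions $\partial_Y\psi_j+i\partial_X\psi_j$ tend to $1$ at infinity and have the boundary values $pe^{-i\theta}$ and $qe^{-i\theta}$. Cauchy's theorem, applied to them and to their squares, gives
\begin{equation}\label{flux}
\int_0^\ell p\,ds=\int_0^\ell q\,ds=\int_0^\ell p^2\,dX=\int_0^\ell q^2\,dX=\pi .
\end{equation}
In terms of the parameters
\begin{equation}\label{par}
a=\frac{\rho_1(c-U_1)^2}{Tk},\qquad b=\frac{\rho_2(c-U_2)^2}{Tk},\qquad \gamma=\frac{g(\rho_1-\rho_2)}{Tk^2},
\end{equation}
Bernoulli's law and the Young--Laplace condition state that $\kappa-\frac a2p^2+\frac b2q^2-\gamma Y$ is constant on $\mS$. Integrating against $dX$ and using \eqref{flux}, we find the constant. Thus the equation for steady waves is
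\begin{equation}\label{eq}
\kappa=\frac a2\,p^2-\frac b2\,q^2-f,\qquad\text{where}\quad f=\frac{a-b}2-\gamma Y .
\end{equation}

By a \emph{splash wave} we mean a solution of \eqref{psi} and \eqref{eq} whose interface is a smooth, symmetric, periodic immersed curve that descends strictly from crest to trough and touches itself, without crossing, at exactly one point per wavelength. The gradients $\nabla\psi_j$ are required to be continuous up to the interface. One bubble per wavelength is cut off from one of the fluids, and by \eqref{psi} the fluid inside it is at rest in the moving frame. The derivation of \eqref{flux} and \eqref{eq} applies to such configurations as well.

The problem has two symmetries. One is the \emph{shift} by half a period. The other is the rotation $(X,Y)\mapsto(\pi-X,-Y)$, which we call the \emph{exchange of the fluids}. It interchanges $a$ and $b$, preserves $\gamma$, and replaces $(\theta,\kappa,p,q)(s)$ by $(\theta,-\kappa,q,p)(\ell-s)$.

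Let $\phi_1+i\psi_1$ be holomorphic in $\Omega_1$, with $\phi_1=0$ on $X=0$. Its inverse $z(x+iy)$ maps the half-plane $y<0$ conformally onto $\Omega_1$, and $z'=e^{-\tau+i\theta}$, where $\tau$ and the extension of $\theta$ are periodic harmonic functions that vanish at infinite depth. On $y=0$ we have
\begin{equation}\label{conf}
p=e^\tau,\qquad dx=p\,ds,\qquad [\tau]=0,\qquad \mC\tau'=\tau_y=\kappa e^{-\tau}.
\end{equation}
Here a prime denotes $d/dx$, square brackets denote the average over a period, and $\mC$ is the periodic Hilbert transform (see the Appendix). The arc $0\le s\le\ell$ corresponds to $0\le x\le\pi$.

For the bifurcation theory we regard $\theta$ as a function of $t=\pi s/\ell$, as in \cite{ASW}. Fix $\alpha\in(0,1)$. An odd $2\pi$-periodic function $\theta\in C^{0,\alpha}$ with $[\cos\theta]>0$ determines $\ell=\pi/[\cos\theta]$, and hence the curve $\mS$. Let $\mO$ be the open set of those $\theta$ for which $\mS$ is simple. We fix all parameters except $c$ and let $\Sigma$ be the closure in $\R\times\mO$ of the set of solutions $(c,\theta)$ with $\theta\not\equiv0$.

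The quadratic function $c\mapsto a+b$ has the minimum value
\begin{equation}\label{W}
W=\frac{\rho_1\rho_2(U_1-U_2)^2}{(\rho_1+\rho_2)Tk},\qquad\text{attained at}\quad \bar c=\frac{\rho_1U_1+\rho_2U_2}{\rho_1+\rho_2}.
\end{equation}
Whenever we discuss $\Sigma$ we assume that
\begin{equation}\label{stand}
|\gamma|<\tfrac13,\qquad W<1+\gamma,
\end{equation}
which is true for large $k$. The dispersion relation $a+b=1+\gamma$ then has two roots $c_-<\bar c<c_+$. The next result is essentially that of \cite{ASW}. A proof in the present formulation is given in the Appendix.

\begin{theorem}\label{bif}
(i) For every solution in $\Sigma$ the functions $\theta,p,q$ are smooth, and convergence in $\Sigma$ implies their convergence in every $C^m$.

(ii) The points $(c_\pm,0)$ belong to $\Sigma$. Near each of them $\Sigma$ is a curve, parametrized by a small real $\nu$, along which
\[\theta=-\nu\sin t+o(\nu),\quad p=1-\nu\cos t+o(\nu),\quad q=1+\nu\cos t+o(\nu)\qquad\text{in }C^2.\]

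(iii) If $(c,0)$ is a limit of nontrivial solutions whose angles do not change sign on $(0,\pi)$, then $c=c_\pm$.

(iv) The connected component $\mK_\pm$ of $\Sigma$ through $(c_\pm,0)$ is either noncompact or contains a second point with $\theta\equiv0$.
\end{theorem}

\section{The fluid speeds remain monotone between crest and trough}

Differentiation of \eqref{eq} gives $\kappa_s=D+\gamma\sin\theta$, where
\[D=a\,pp_s-b\,qq_s .\]
We call a nontrivial solution with $\theta\in\mO$ a \emph{monotone wave} if
\begin{equation}\label{mon}
p_s\ge0,\qquad -q_s\ge0,\qquad \tfrac14D+\gamma\sin\theta\ge0\qquad\text{on }[0,\ell].
\end{equation}
The last condition is equivalent to $\kappa_s\ge\frac34D$, and is redundant if $\gamma=0$. The class of monotone waves is invariant under the exchange of the fluids. (For a single fluid, a positivity assumption of a similar kind underlies Okamoto's uniqueness theorem for Crapper's waves \cite{Ok}.) We say that an odd function is \emph{strictly positive} if it is bounded below on $0\le t\le\pi$ by a positive multiple of $\sin t$. This is an open condition among odd periodic $C^1$ functions.

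\begin{theorem}\label{shape}
For a monotone wave, $\theta$ is convex on $[0,\ell]$, and
\begin{gather}
-\pi<\theta<0,\qquad 0<X<\pi\qquad\text{on }(0,\ell),\label{geo1}\\
\int_0^\ell|\cos\theta|\,ds\le3\pi,\qquad |Y|\le H\le\ell\le H+3\pi .\label{geo2}
\end{gather}
If $M\ge0$ is such that $\kappa\le Mp$, then
\begin{equation}\label{hopf}
p_s\ge\tfrac1{12}\,e^{-M}p^2\,|\theta|\qquad\text{on }[0,\ell].
\end{equation}
The functions $-\theta$, $p_s$ and $-q_s$ are strictly positive.
\end{theorem}

\begin{proof}
Since $\kappa_s\ge0$, the function $\theta$ is convex. It vanishes at the endpoints but not identically, so $-\theta$ is strictly positive. If $X$ were equal to $0$ or $\pi$ somewhere in $(0,\ell)$, then by symmetry $\mS$ would not be simple. Hence $0<X<\pi$.

Suppose that $\theta$ first reaches $-\pi$ at $s_1$. On $[0,s_1)$ the curvature is negative and $1/|\kappa|$ is a nondecreasing function of $\vartheta=-\theta$. Therefore
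\[X(s_1)=\int_0^\pi\frac{\cos\vartheta}{|\kappa|}\,d\vartheta\le0,\]
which is impossible. This proves \eqref{geo1}. In particular, $Y$ decreases strictly from the crest $s=0$ to the trough $s=\ell$.

By the convexity of $\theta$, the function $X$ has at most three intervals of monotonicity. This gives the first inequality in \eqref{geo2}, and with it $H\le\ell\le H+3\pi$. The normalization of the mean level reads $-\pi Y(\ell)=\int_0^\ell X|Y_s|\,ds\in(0,\pi H)$, so that $|Y|\le H$.

To prove \eqref{hopf}, consider the harmonic function $w=\tau_x$ in the half-strip $0<x<\pi$, $y<0$. It vanishes on the vertical sides and is nonnegative on the top. Differentiating the last equation in \eqref{conf}, we get
\[w_y=e^{-\tau}(\kappa'-\kappa\tau')\ge-Mw\qquad\text{on }y=0 .\]
The bounded harmonic function $w_y+Mw$ also vanishes on the sides, so it is nonnegative throughout. Hence
\begin{equation}\label{wdown}
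w(x,-h)\le e^{Mh}\,\tau'(x)\qquad\text{for all }h>0 .
\end{equation}
Since $w$ is odd, Poisson's formula takes the form
\[w(x,-h)=\frac1\pi\int_0^\pi\frac{\sinh h\,\sin x\,\sin\xi}{(\cosh h-\cos(x-\xi))(\cosh h-\cos(x+\xi))}\,\tau'(\xi)\,d\xi .\]
Comparing the kernels at the depths $h$ and $1$, we obtain
\[w(x,-h)\le\frac{\sinh h}{(\cosh h-1)^2}\,\frac{(\cosh1+1)^2}{\sinh1}\,w(x,-1).\]
The factor on the right has integral less than $11$ over $h\ge1$. By the Cauchy--Riemann equation $\theta_y=-w$ and \eqref{wdown},
\[|\theta(x)|=\int_0^\infty w(x,-h)\,dh\le12\,e^M\tau'(x).\]
This is \eqref{hopf}, because $p_s=p^2\tau'$. Since $p>0$, some finite $M$ is always admissible, so $p_s$ is strictly positive. Exchanging the fluids gives the same conclusion for $-q_s$.
\end{proof}

Let $\mM\subset\Sigma$ consist of the monotone waves, their shifts, and the two points $(c_\pm,0)$.

\begin{corollary}\label{cone}
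The set $\mM$ is closed in $\Sigma$. It is a neighborhood in $\Sigma$ of $(c_\pm,0)$, and of every monotone wave for which $\frac14D+\gamma\sin\theta$ is strictly positive. If $\gamma=0$, then $\mK_\pm\subset\mM$.
\end{corollary}

\begin{proof}
Closedness follows from Theorem \ref{bif}(i) and (iii). On the curves of Theorem \ref{bif}(ii), the three functions in \eqref{mon} equal, up to $o(\nu)$ in $C^1$,
\[\nu\sin t,\qquad\nu\sin t,\qquad\tfrac14(1-3\gamma)\,\nu\sin t .\]
So the waves with small $\nu>0$ are monotone, and those with small $\nu<0$ become monotone after a shift. The assertion about monotone waves follows from Theorems \ref{bif}(i) and \ref{shape}. If $\gamma=0$, a nontrivial wave has $a+b>0$, so $D$ is strictly positive for every monotone wave. Then $\mM$ is both open and closed.
\end{proof}

\section{Bounds on the speed, curvature and amplitude}

We now estimate the monotone waves that satisfy
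\begin{equation}\label{hyp}
2|\gamma|\,\ell\le a-b .
\end{equation}
By \eqref{geo2}, this condition implies
\begin{equation}\label{fpos}
0\le f\le a-b,\qquad\text{and hence}\qquad\kappa\le\frac a2\,p^2 .
\end{equation}
If $\gamma=0$, it can always be arranged by exchanging the fluids. In this section $C$ denotes various absolute constants.

\begin{theorem}\label{bound}
There is an absolute constant $a_0\in(0,\frac14)$ such that every monotone wave with \eqref{hyp} satisfies
\begin{gather}
a_0\le a\le8,\qquad |\nabla\psi_1|\le C,\qquad|\nabla\psi_2|\le C,\qquad|\kappa|\le C,\label{b1}\\
\ell^2\min_\mS f\le48\pi^2 .\label{b2}
\end{gather}
Moreover, for every $\ell_*$ there is $\sigma=\sigma(\ell_*)>0$ such that, if $\ell\le\ell_*$, then
\begin{equation}\label{b3}
X(s)\ge\sigma s,\qquad a\,pp_s\ge\sigma|\theta|\qquad\text{on }[0,\ell].
\end{equation}
\end{theorem}

For $\gamma=0$ and $a\ne b$, \eqref{b2} gives the explicit amplitude bound $H<10\pi/\sqrt{|a-b|}$.

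As in \cite{CSV}, we work with the representation
\begin{equation}\label{ker}
(\mC F')(x)=\mathrm{PV}\!\int_{-\pi}^\pi K(x-\xi)\{F(x)-F(\xi)\}\,d\xi,\qquad K(\xi)=\frac1{4\pi\sin^2(\xi/2)},
\end{equation}
valid for smooth periodic $F$. Let $w$ be odd and $r$ even. Then \eqref{ker} yields the commutator formula
\[\big(\mC(rw)'-r\,\mC w'\big)(x)=\mathrm{PV}\!\int_0^\pi K_o(x,\xi)\,w(\xi)\{r(x)-r(\xi)\}\,d\xi,\]
where $K_o(x,\xi)=K(x-\xi)-K(x+\xi)$ is positive on $(0,\pi)^2$. Multiplying by $rw$ and symmetrizing, we obtain
\begin{multline}\label{picone}
\int_0^\pi\big\{rw\,\mC(rw)'-r^2w\,\mC w'\big\}\,dx\\
=\frac12\int_0^\pi\!\!\int_0^\pi K_o(x,\xi)\,w(x)w(\xi)\{r(x)-r(\xi)\}^2\,d\xi\,dx .
\end{multline}
This is the well-known ground state representation (see \cite{FS}), written for odd functions.

The velocities will be controlled by the following lemma. It holds for any smooth simple interface, whether or not \eqref{eq} is satisfied.

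\begin{lemma}\label{tip}
Suppose that $p$ attains its maximum $P$ at $s=\ell$, and that $\kappa(\ell)\le\mu P$ for some $\mu\ge1$. Then
\[\log P\le2\mu,\qquad P\log\mu\le e^2\mu\int_0^\ell p^2\,ds .\]
\end{lemma}

We prove the lemma after the theorem.

\begin{proof}[Proof of Theorem \ref{bound}]
Note that $a>0$, since otherwise \eqref{hyp} and \eqref{eq} would give $\kappa\equiv0$.

\emph{Upper bound on $a$.} By \eqref{mon} we have $\kappa'\ge\frac34ap^2\tau'$ on $[0,\pi]$. Together with \eqref{conf} and \eqref{fpos}, this gives an inequality that no longer involves the upper fluid:
\[\mC\tau''=e^{-\tau}(\kappa'-\kappa\tau')\ge\frac a4\,p\,\tau' .\]
By Theorem \ref{shape}, $r=(\sin x)/\tau'$ is smooth and even. We apply \eqref{picone} with $w=\tau'$ and use $\mC(\sin x)'=\sin x$ to get
\[\frac a4\int_0^\pi p\sin^2x\,dx\le\frac\pi2 .\]
Since $[\log p]=0$ and $[\log\sin^2x]=-\log4$, Jensen's inequality shows that the integral is at least $\pi/4$. Hence $a\le8$.

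\emph{The velocities and the curvature.} By monotonicity and \eqref{flux},
\begin{equation}\label{decay}
p(s)\le\frac\pi{\ell-s},\qquad q(s)\le\frac\pi s .
\end{equation}
Let $s_0\in(0,\ell)$ be a zero of $\kappa$ and let $p_0=p(s_0)$. We claim that $p_0\le2$. Since $\ell\ge\pi$, this follows from \eqref{decay} if $s_0\le\ell/2$. Otherwise $q(s_0)\le2$, and \eqref{eq} and \eqref{fpos} give $\frac a2p_0^2\le2b+(a-b)\le2a$.

For $s\ge s_0$, \eqref{mon} implies $\kappa\ge\frac38a(p^2-p_0^2)\ge\frac38ap(p-p_0)$, while $\int_{s_0}^\ell\kappa\,ds<\pi$ by \eqref{geo1}. For $s\le s_0$ we have $p\le p_0$. Therefore
\begin{equation}\label{L2}
b\int_0^\ell q^2\,ds\le a\int_0^\ell p^2\,ds\le\frac{8\pi}3+\pi ap_0<19\pi,
\end{equation}
where the first inequality holds because $\int_0^\ell\kappa\,ds=0$ and $f\ge0$.

Let $P=p(\ell)$. By \eqref{fpos}, Lemma \ref{tip} applies with $\mu=\max\{16,aP\}$. If $\mu=aP$, then its second inequality and \eqref{L2} give $\log\mu\le19\pi e^2$. So $\mu\le C$ in either case, and its first inequality gives $P\le C$.

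The maximum $Q=q(0)$ of $q$ is at least $1$, by the analogue of $[\tau]=0$ for the upper fluid. Hence
\[-\kappa(0)\le\frac b2\,Q^2+8\le\max\{16,bQ\}\,Q .\]
After exchanging the fluids, the same argument gives $Q\le C$. The maximum principle extends these bounds to $|\nabla\psi_j|$ in $\Omega_j$, and \eqref{eq} gives $|\kappa|\le Ca$.

\emph{Lower bound on $a$.} We have $|\theta|\le\frac a2\int_0^\ell p^2\,ds\le Ca$. If $a$ is small, it follows that $\ell\le2\pi$ and $\|\theta\|_{C^1}\le Ca$. Also $b+|\gamma|\le a$ by \eqref{hyp}. Then the estimate \eqref{small} of the Appendix gives $\|\theta\|_{C^{0,\alpha}}\le Ca\|\theta\|_{C^{0,\alpha}}$. This is impossible if $a$ is smaller than an absolute constant, and \eqref{b1} is proved.

\emph{The length.} Let $f_0=\min_\mS f$. We may assume that $f_0\ell^2\ge32\pi^2$. On $[0,\ell/2]$, \eqref{decay} gives $\kappa\le16\pi^2/\ell^2-f_0\le-f_0/2$. Consequently
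\[3\pi\ge\int_0^{\ell/2}|\cos\theta|\,ds\ge\frac2\pi\int_0^{\ell/2}\Big|\theta+\frac\pi2\Big|\,ds\ge\frac2\pi\cdot\frac{f_0\ell^2}{32},\]
which is \eqref{b2}.

\emph{The lower fluid does not pinch.} By the curvature bound, there is an absolute constant $r_0\in(0,1)$ such that
\begin{equation}\label{r0}
\cos\theta\ge\tfrac12\qquad\text{on }[0,r_0]\cup[\ell-r_0,\ell].
\end{equation}
Thus $X(s)\ge s/2$ on $[0,r_0]$. Suppose that the minimum of $X$ over $[r_0,\ell]$ is attained at an interior point $s_1$, so that $\theta(s_1)=-\pi/2$. The horizontal segment joining the line $X=0$ to this point lies in the lower fluid. Hence $\int_0^{s_1}p\,ds$, which is the value of $\phi_1$ at the point, is at most $PX(s_1)$. For $s\le s_1$, \eqref{fpos} now gives
\[\theta(s)\ge-\frac\pi2-\frac a2\int_0^{s_1}p^2\,ds\ge-\frac\pi2-CX(s_1),\]
so that $\cos\theta(s)\ge-CX(s_1)$. Integration yields $X(s_1)\ge r_0/2-C\ell X(s_1)$. Wherever the minimum is attained, we conclude that
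\begin{equation}\label{neck}
X\ge\frac{r_0}{2+C\ell_*}\qquad\text{on }[r_0,\ell].
\end{equation}
This proves the first inequality in \eqref{b3}.

By \eqref{r0}, \eqref{neck} and the curvature bound, $\Omega_1$ contains a disk tangent to $\mS$ at the crest, of radius depending only on $\ell_*$, together with all its downward translates. The function $-\psi_1$ is positive and harmonic in $\Omega_1$. By the maximum principle it is at least $Y(\ell)-Y$ below the trough level. Harnack's inequality along the line $X=0$ therefore bounds it from below at the center of the disk. Harnack's inequality in the disk then bounds $p(0)=\min p$ from below. Both bounds depend only on $\ell_*$. The second inequality in \eqref{b3} follows from $a\ge a_0$ and \eqref{hopf}, in which we may take $M=aP/2\le C$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tip}]
Evaluating \eqref{conf} and \eqref{ker} at the maximum point $x=\pi$ of $\tau$, we get
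\[\int_{-\pi}^\pi K(\xi)\{\tau(\pi)-\tau(\pi-\xi)\}\,d\xi\le\mu,\]
with a nonnegative integrand. Since $K\ge1/(4\pi)$ and $[\tau]=0$, the first inequality follows.

The periodic Poisson kernel at depth $h$ is at most $hK$, so that $\tau(\pi,0)-\tau(\pi,-h)\le\mu h$. In particular $|z'(\pi-i/\mu)|\le e/P$. Because $z$ is injective, the distortion estimate \eqref{koebe} gives
\[\frac1{|z'(\pi-ih)|}\ge\frac P{e\mu h}\qquad\text{for }h\ge1/\mu .\]
Now $1/z'(\zeta)$ is a holomorphic function of $e^{-i\zeta}$ in the unit disk. By the Fej\'er--Riesz inequality \eqref{FR},
\[\int_0^\ell p^2\,ds=\int_0^\pi p\,dx\ge\int_{1/\mu}^1\frac{e^{-h}\,dh}{|z'(\pi-ih)|}\ge\frac{P\log\mu}{e^2\mu}.\qedhere\]
\end{proof}

\section{The ends of the continua}

We first identify the possible limits of the waves estimated in Section 4, and then prove the main results.

\begin{theorem}\label{limits}
Fix $\gamma$. Every sequence of monotone waves satisfying \eqref{hyp} has a subsequence along which the parameters $a_n,b_n$ converge to limits $a,b$ and one of the following holds:
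\begin{itemize}
\item[$(A_1)$] $\theta_n$ converges in $\mO$;
\item[$(A_2)$] $\ell_n$ converges, and $\theta_n,p_n,q_n$ converge in every $C^m$, to an overhanging splash wave whose bubbles consist of the upper fluid and which satisfies $(a-b)H^2\ge1/C$, with $C$ absolute;
\item[$(A_3)$] $H_n\to\infty$ and $a=b=2/\pi$.
\end{itemize}
\end{theorem}

\begin{proof}
By \eqref{b1} we may assume that $a_n$ and $b_n$ converge.

Suppose first that $\ell_n\to\infty$. Then $H_n\to\infty$ by \eqref{geo2}, $\gamma=0$ by \eqref{hyp}, and the constant $f=(a_n-b_n)/2$ tends to $0$ by \eqref{b2}. Omitting the index $n$ and integrating \eqref{eq} against $dX$, we have
\[\sin\theta(s)=\frac a2\int_0^sp^2\,dX+\frac b2\int_s^\ell q^2\,dX-\frac{\pi b}2-fX(s).\]
By \eqref{geo2} we can choose $s\in[\ell/4,3\ell/4]$ with $|\cos\theta(s)|\le6\pi/\ell$, so that $\sin\theta(s)\to-1$. By \eqref{decay} and \eqref{flux}, both integrals are then at most $4\pi^2/\ell$ in absolute value. Hence $\pi b_n/2\to1$, and $(A_3)$ holds.

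Suppose now that $\ell_n$ is bounded. By \eqref{b1} we may assume that $\ell_n\to\ell$ and $\theta_n\to\theta$ in $C^{0,\alpha}$. If $\theta\in\mO$ we have $(A_1)$. So assume that the limiting curve is not simple.

\emph{The point of contact.} The limit $\theta$ is convex, not identically zero, and takes values in $[-\pi,0]$ on $[0,\ell]$. By \eqref{mon} and \eqref{b3}, $\theta_{ss}\ge\frac34\sigma|\theta|$ in the sense of distributions. So $\theta$ is strictly convex and $Y$ is strictly decreasing. Since $\sigma s\le X\le\pi$, the curve can fail to be simple only if $X(s_*)=\pi$ for some $s_*\in(0,\ell)$.

In particular $X$ is not strictly increasing, so $\min\theta<-\pi/2$. Thus the curve overhangs, and $X$ first increases, then decreases, and finally increases to $\pi$, each time strictly. It follows that $s_*$ is unique and that $\theta(s_*)=-\pi/2$. The curve touches itself at exactly one point per period, and the arc $s_*\le s\le2\ell-s_*$ encloses a bubble of the upper fluid.

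\emph{Uniform regularity.} We show by induction on $m\ge0$ that $\theta_n$ is bounded in $C^{m,\alpha}$. Constants may now depend on the sequence and on $m$, but not on $n$. By \eqref{eq}, it suffices to deduce from such a bound that $p_n$ and $q_n$ are bounded in $C^{m,\alpha}$. This follows from \eqref{b1} and the local boundary Schauder estimates \cite{GT}, except for $q_n$ near $s_*$.

There the upper fluid occupies a channel $|X-\pi|<d_n(Y)$, where $Y$ ranges over a fixed interval around $Y(s_*)$, with $d_n>0$ and $|d_n''|\le C$. Let $Y_1$ be close to $Y(s_*)$ and $n$ large, so that $d=d_n(Y_1)$ is small. Since $d_n(Y_1+h)+d_n(Y_1-h)\le2d+Ch^2$, we have $d_n\le C_1d$ for $|Y-Y_1|\le\sqrt d$. In this part of the channel we compare the stream function of the $n$th wave with the harmonic function
\[C\,\frac{\cos(\omega(X-\pi))\,\cosh(\omega(Y-Y_1))}{\cosh(\omega\sqrt d)},\qquad\omega=\frac1{C_1d},\]
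and obtain
\begin{equation}\label{exp}
0\le\psi_2\le C\exp\Big(-\frac1{2C_1\sqrt d}\Big)\qquad\text{for }|Y-Y_1|\le\tfrac12\sqrt d .
\end{equation}
The disk of radius $d/2$ about $(\pi-d,Y_1)$ meets only one wall of the channel. The Schauder estimate in this disk loses only a power of $d$. So \eqref{exp} bounds the $C^{m+1,\alpha}$ norm of $\psi_2$, on the fluid part of the concentric disk of radius $d/4$, by $Cd$. For two points of the wall, either one lies in the smaller disk about the other, or their distance is at least a quarter of both values of $d$. In both cases the H\"older quotient of the $m$th derivative of $q_n$ is bounded. This completes the induction.

\emph{Passage to the limit.} Along a subsequence, $\theta_n,p_n,q_n$ converge in every $C^m$. The stream functions are uniformly Lipschitz and satisfy $|\psi_j-Y|\le H_n$ in their domains. They therefore converge to solutions of \eqref{psi} for the limiting curve, with $\psi_2=0$ in the bubbles. By the Schauder estimates, the limits of $p_n$ and $q_n$ are the boundary speeds of these flows, and by \eqref{exp} the gradient of $\psi_2$ tends to zero at the point of contact. Equation \eqref{eq} passes to the limit, so we have a splash wave.

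On $[s_*,\ell]$ we have $q=0$. Hence $\kappa\ge-(a-b)$ and $\cos\theta\ge-(a-b)\ell$ there. With \eqref{r0} we get
\[0=\int_{s_*}^\ell\cos\theta\,ds\ge\frac{r_0}2-(a-b)\ell^2 .\]
Finally, \eqref{b1} gives $1=\int_0^{s_*}\kappa\sin\theta\,ds\le CH$, so that $\ell\le H+3\pi\le CH$ with absolute constants. This proves $(A_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
As $k\to\infty$ we have $\gamma\to0$ and $W\to0$. We take $k$ so large that \eqref{stand} holds and $W<a_0$. These conditions, and those imposed below, hold for every $k$ if $\gamma=0$ and $U_1=U_2$. We first show that Theorem \ref{bound} applies, up to the two symmetries, to every nontrivial wave in $\mK$.

If $\rho_1=\rho_2$, then $\gamma=0$ and this follows from Corollary \ref{cone}.

If $\rho_1\ne\rho_2$, we may assume that $\rho_1>\rho_2$, by exchanging the fluids and reversing the sign of $g$. By \eqref{par},
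\[\Big|\sqrt b-\sqrt{(1-\ep)a}\,\Big|\le|U_1-U_2|\sqrt{\rho_2/(Tk)}\qquad\text{for all }c .\]
So for large $k$ we have $a>a_0$ at $c=c_\pm$, and
\begin{equation}\label{gap}
\tfrac12\ep a\le a-b\le2\ep a\qquad\text{whenever }a\ge a_0/2 .
\end{equation}
Put $\delta=\ep a_0/4$ and $\ell_*=15\pi/\sqrt\delta$, and require in addition that
\[|\gamma|\,\ell_*\le\delta/4,\qquad|\gamma|<\sigma(\ell_*)/4 .\]
Let $\mM_*$ be the subset of $\mM$ on which $a\ge a_0/2$ and $\ell\le\ell_*$. By Corollary \ref{cone}, it is closed in $\Sigma$ and is a neighborhood of $(c_\pm,0)$.

A monotone wave in $\mM_*$ has $a-b\ge\delta$. It therefore satisfies \eqref{hyp}, and even $f\ge(a-b)/4$. Theorem \ref{bound} gives
\begin{equation}\label{boot}
a\ge a_0,\qquad\ell<\frac{14\pi}{\sqrt\delta},\qquad\tfrac14D+\gamma\sin\theta\ge\big(\tfrac14\sigma-|\gamma|\big)|\theta| .
\end{equation}
By Corollary \ref{cone} again, this wave and its shift are interior points of $\mM_*$. Thus $\mM_*$ is open and closed in $\Sigma$, and $\mK\subset\mM_*$, as required.

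In both cases, Theorem \ref{shape} and \eqref{b1} give the shape and the bounds stated in (i). Moreover, $\max\{a,b\}\ge a_0>W$ on $\mK$, so $c$ never equals $\bar c$ there. Being connected, $\mK$ contains only one of the points $(c_\pm,0)$. Since $\mK\subset\mM$, it contains no other flat solution. By Theorem \ref{bif}(iv), $\mK$ is not compact. This proves (i).

Along an escaping sequence $c$ is bounded, and $\mK$ is closed in $\R\times\mO$. So alternative $(A_1)$ of Theorem \ref{limits} cannot occur. If $\rho_1\ne\rho_2$, then $(A_3)$ is excluded by \eqref{boot}. If $\rho_1=\rho_2$ and $U_1\ne U_2$, then $a=b$ only at $c=\bar c$, where $a+b=W<\frac14$, and again $(A_3)$ is excluded. Only $(A_2)$ remains, which proves (ii).

In (iii), the bubbles consist of the lighter fluid by $(A_2)$ and our normalization $\rho_1>\rho_2$. The upper bound follows from \eqref{boot}. The lower bound follows from $(A_2)$, since $a-b\le16\ep$ by \eqref{gap}.

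In case (iv) we have $a=b$ for all $c$, which rules out $(A_2)$. Hence every subsequence of an escaping sequence has a further subsequence satisfying $(A_3)$, and (iv) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{iff}]
If $(\rho_1,U_1)\ne(\rho_2,U_2)$, apply Theorem \ref{main} with $k=2\pi n/L$ for a large integer $n$. Otherwise $f\equiv0$. Suppose that there is a splash wave. By the symmetries we may assume that its crest is at $s=0$ and that its point of contact $s_*$ lies on $X=\pi$. Then $\theta(s_*)=-\pi/2$, and $\kappa=\frac a2p^2\ge0$ on $[s_*,\ell]$. So $\theta$ increases from $-\pi/2$ to $0$ on this interval. This gives $X(\ell)>X(s_*)=\pi$, a contradiction.
\end{proof}

\noindent{\bf Remark.} To see that Theorem \ref{main} cannot hold for all $k$, let $\gamma=0$. By bifurcation from a simple eigenvalue with $a$ as an extra parameter, and by the shift symmetry, the nontrivial solutions near $(a,b,\theta)=(0,1,0)$ are given by $a+b=1-\nu^2h(a,\nu)$. Here $\nu$ is the first Fourier coefficient of $\theta$ and $h$ is smooth. Crapper's formula \cite{Cr}, which applies when $a=0$, shows that $h(0,0)>0$. Now fix a small ratio $\rho_2/\rho_1$, so that $a$ is small near $c=\bar c$, and let $W$ be slightly less than $1$. The relation becomes
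\[\frac{\rho_1+\rho_2}{Tk}\,(c-\bar c)^2+\nu^2h=1-W,\]
which describes a small closed loop through both points $(c_\pm,0)$.

\section{Physical interpretation}

The parameters $a$ and $b$ are the Weber numbers of the two streams relative to the wave. The function $f$ is, in units of $Tk$, the pressure difference that would act across the interface if both fluids were at rest there. By \eqref{decay}, both fluids are indeed almost at rest along the flanks of a tall wave. When gravity is negligible, each flank is therefore close to a circular arc of curvature $|f|$, bulging towards the fluid with the lower stagnation pressure.

An arc of length $\ell$ bulges by a distance of order $|f|\ell^2$, and neighboring flanks meet when this distance is comparable to the wavelength. This accounts for the factor $\ep^{-1/2}$ in Theorem \ref{main}(iii), and for the fact that the lighter fluid is the one that is trapped. As the neck closes, the flow behind it dies out.

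For identical fluids $f$ vanishes, and the wave turns into an array of ever longer fingers. The stagnation pressure $\frac12\rho_1(c-U_1)^2$, acting over one wavelength $2\pi/k$, must then balance the tension $2T$ of two nearly vertical flanks. This is the limit in Theorem \ref{main}(iv). The limiting relative speed is $2/\sqrt\pi\approx1.13$ times that of infinitesimal waves. Elongating fingers were also observed in the time-dependent computations of Hou, Lowengrub and Shelley \cite{HLS} for a vortex sheet between fluids of equal density.

\section{Appendix}

The periodic Hilbert transform is defined by $\mC1=0$, $\mC\cos nx=\sin nx$ and $\mC\sin nx=-\cos nx$ for $n\ge1$. Thus $F\mapsto\mC F'$ is the Dirichlet--Neumann operator of the lower half-plane. The Poisson kernel at depth $h$ is the $2\pi$-periodization of $h/(\pi(\xi^2+h^2))$, while $K$ is the periodization of $1/(\pi\xi^2)$. This gives \eqref{ker} and the comparison of kernels used in Lemma \ref{tip}.

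Koebe's distortion theorem \cite[Theorem 1.3]{Po} states that an injective holomorphic function $G$ in the unit disk satisfies $|G'(r)|\le|G'(0)|(1+r)/(1-r)^3$ for $0\le r<1$. Taking $G(\zeta)=z\big(\pi-ih_0\frac{1+\zeta}{1-\zeta}\big)$, we obtain
\begin{equation}\label{koebe}
|z'(\pi-ih)|\le\frac h{h_0}\,|z'(\pi-ih_0)|\qquad\text{for }h\ge h_0>0 .
\end{equation}
The Fej\'er--Riesz inequality \cite[Theorem 3.13]{Du} states that
\begin{equation}\label{FR}
\int_{-1}^1|G(r)|\,dr\le\frac12\int_{-\pi}^\pi|G(e^{ix})|\,dx
\end{equation}
for every $G$ that is holomorphic in the unit disk and continuous on its closure.

\begin{proof}[Proof of Theorem \ref{bif}]
For every $m\ge0$, the map $\theta\mapsto(p,q)$ is smooth from $\mO\cap C^{m,\alpha}$ to $C^{m,\alpha}$. To see this, fix a reference interface. Extend the displacement of a nearby interface, by a fixed bounded linear operator, to a periodic $C^{m+1,\alpha}$ vector field that vanishes for large $|Y|$. The resulting diffeomorphism turns \eqref{psi} into a Dirichlet problem for $\psi_j-Y$ on a fixed domain, for an operator in divergence form whose $C^{m,\alpha}$ coefficients depend smoothly on $\theta$. The map $X+iY\mapsto e^{\mp i(X+iY)}$ makes the domain bounded, and the claim follows from Schauder theory \cite[Chapters 6 and 8]{GT} and the implicit function theorem.

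Equation \eqref{eq} is equivalent to
\[\theta=\mG(\theta):=\frac\ell\pi\int_0^t\big(R-[R]\big)\,dt,\qquad R=\frac a2p^2-\frac b2q^2+\gamma Y,\]
where the average is taken in $t$. The map $\mG$ is smooth from $\mO\cap C^{m,\alpha}$ to $C^{m+1,\alpha}$. This proves (i), and shows that $\mG$ is locally compact in $C^{0,\alpha}$. Since $\mG$ is linear in $(a,b,\gamma)$ and $\mG(0)=0$, we also have
\begin{equation}\label{small}
\|\mG(\theta)\|_{C^{0,\alpha}}\le C(a+b+|\gamma|)\,\|\theta\|_{C^{0,\alpha}}
\end{equation}
in a fixed neighborhood of $\theta=0$.

If $\theta=\nu\sin nt$, then to first order in $\nu$ the interface is $Y=-\frac\nu n\cos nX$, and $\psi_{1,2}=Y+\frac\nu ne^{\pm nY}\cos nX$. Hence $p=1+\nu\cos nt$ and $q=1-\nu\cos nt$ to first order, and
\[\big(I-\mG'(0)\big)\sin nt=\frac1n\Big(n+\frac\gamma n-a-b\Big)\sin nt .\]
By \eqref{stand}, the numbers $n+\gamma/n$ are distinct, and the eigenvalue with $n=1$ crosses zero transversally at $c=c_\pm$. So (ii) follows from the Crandall--Rabinowitz theorem \cite{CR}, applied in $C^{2,\alpha}$, together with (i). In the situation of (iii), a subsequence of the normalized angles converges to a nonzero element of the kernel. This is a multiple of some $\sin nt$, and the sign condition forces $n=1$.

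Finally, the Leray--Schauder index of the zero solution changes at $c_\pm$. Rabinowitz's theorem (\cite{Ra}, \cite[Theorem II.3.3]{Ki}) asserts that a compact component bifurcating from such a point contains a second trivial solution. Its proof uses the degree only in an arbitrarily small neighborhood of that component, so it applies to a locally compact map on the open set $\R\times\mO$. This gives (iv).
\end{proof}

\end{document}
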